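\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Log}{\operatorname{Log}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\title{On Breiman's problem for dependent marks\\ and a conjecture of Misiewicz}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X_i,Y_i)$ be i.i.d.\ copies of a pair $(X,Y)$ with $Y>0$ and $\E(|X|\mid Y)$ bounded, the dependence between $X$ and $Y$ being otherwise arbitrary. We give an explicit necessary and sufficient condition for $\sum X_iY_i/\sum Y_i$ to converge in distribution. The weights need not lie in any domain of attraction. Even so, if $Y$ has a moment of some positive order, then every limit is constant or follows one of Breiman's generalized arcsine laws. Without such a moment there are limits that come neither from stable laws nor from slow variation. The same mechanism disproves Misiewicz's conjecture that a norm admitting a nonconstant norm-dependent characteristic function is the norm of a subspace of some $L_p$, $0<p\le2$.
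\end{abstract}

\section{Introduction and results}

Let $(X,Y),(X_1,Y_1),\ldots$ be i.i.d.\ pairs of real random variables with $Y>0$. We call $Y$ the weight and $X$ the mark, and we do not assume that they are independent. The standing assumption is that for some finite $M$
\begin{equation}\label{C}
\E(|X|\mid Y)\le M\quad\text{a.s.}
\end{equation}
This covers all integrable marks independent of the weights, and all bounded marks. For $n\ge1$ put
\[
T_n=\sum_{i=1}^nX_iY_i\Big/\sum_{i=1}^nY_i .
\]
By (\ref{C}), $\E|T_n|\le M$, so $\{T_n\}$ is tight and its limit laws are integrable.

Breiman \cite{Br} studied $T_n$ for independent marks. If $\PP\{Y>y\}$ is regularly varying with index $-\beta$, $0\le\beta<1$, then $T_n\to_dT$. For $\beta=0$ the limit has the law of $X$. For $0<\beta<1$ it is determined by
\begin{equation}\label{BL}
\E\frac1{z+iT}=\frac{\E(z+iX^*)^{\beta-1}}{\E(z+iX^*)^{\beta}},\qquad \Re z>0,
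\end{equation}
with $X^*=X$; see Lamperti \cite{La} and the survey \cite{Pi}. A law satisfying (\ref{BL}) for some integrable $X^*$ will be called a \textit{Breiman law of index $\beta$}.

Breiman conjectured that a nondegenerate limit for a single independent mark forces this regular variation. Mason and Zinn \cite{MZ} proved this when $\E|X|^p<\infty$ for some $p>2$. Kevei and Mason \cite{KM} proved it for marks with finite variance and for marks attracted to a stable law of index in $(1,2)$. Pavlenkov \cite{Pa} settles the slowly varying case, and reports a 2026 preprint of Lenzi that claims the conjecture for all integrable marks.

These results all assume independence, which fails for most ratios of sums. Examples are ratio estimators, self-normalized importance sampling, and time averages over regeneration cycles. For dependent pairs, joint attraction of $(Y,XY)$ to a stable law of index less than one is clearly sufficient for convergence, but it is far from necessary. Our first theorem gives the exact condition. For $\Re z>0$ and $x>0$ set
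\[
W_z=Y(z+iX),\qquad Q_x(z)=\E\frac{Y}{x+W_z}\Big/\E\frac{W_z}{x+W_z}.
\]

\noindent\textbf{Theorem 1} \textit{The sequence $T_n$ converges in distribution if and only if $Q_x(z)$ has a finite limit as $x\to\infty$ for every $z>0$. In that case the limit $T$ satisfies}
\[
\E\frac1{z+iT}=\lim_{x\to\infty}Q_x(z),\qquad\Re z>0 .
\]

The second theorem shows that dependence creates no new limit laws when the weights have a moment of positive order.

\medskip\noindent\textbf{Theorem 2} \textit{Suppose that $T_n\to_dT$ and that
\[
\beta:=\sup\{\alpha\in[0,1]:\E Y^\alpha<\infty\}>0 .
\]
If $\beta=1$, then $T$ is constant. If $\beta<1$, then $T$ has a Breiman law of index $\beta$.}\medskip

With slowly varying weights every integrable law is a limit. One might expect that Breiman laws and slow variation together account for all nondegenerate limits. They do not.

\medskip\noindent\textbf{Theorem 3} \textit{There is a pair $(X,Y)$ with $|X|\le1$ for which all the $T_n$ have the same absolutely continuous law $\mu$, although $\mu$ is not a Breiman law of any index in $(0,1)$ and $\PP\{Y>y\}$ is neither slowly nor regularly varying.}\medskip

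In this example the variables $Y(\zeta-X)$, $\zeta>1$, all have the same law up to scale. The two-sided form of this property is classical. Following Eaton \cite{Ea}, a random vector $Z$ in $\R^d$ is a \textit{$d$-dimensional version} of a nondegenerate random variable $Z_0$, with \textit{standard} $N$, if $N(x)>0$ for $x\ne0$ and
\begin{equation}\label{ver}
\langle x,Z\rangle=_dN(x)Z_0,\qquad x\in\R^d .
\end{equation}
The characteristic function of $Z$ is then a function of $N(x)$. Eaton asked which standards occur. Symmetric stable vectors show that $N$ occurs whenever it embeds in $L_p$ for some $0<p\le2$, that is, whenever
\begin{equation}\label{Lp}
N(x)^p=\int_{S^{d-1}}|\langle x,\theta\rangle|^p\sigma(\dd\theta)
\end{equation}
for a finite positive measure $\sigma$. Misiewicz \cite{Mi} conjectured that there are no other standards. This is known when $Z_0$ has a moment of positive order, and Koldobsky \cite{Ko} proved Lisitskii's weaker conjecture that every standard embeds in $L_0$; see \cite{Ko} for the history. To our knowledge Misiewicz's conjecture has remained open.

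\medskip\noindent\textbf{Theorem 4} \textit{For every $d\ge2$ there is a $d$-dimensional version whose standard satisfies (\ref{Lp}) for no $p\in(0,2]$. For $d\ge3$ the standard can be taken to be a norm, arbitrarily close to the Euclidean norm.}\medskip

The restriction $d\ge3$ for norms is necessary, since every norm on the plane embeds in $L_1$.

\medskip\noindent\textbf{Remark 1} Regular variation can fail even in the setting of Theorem 2. Let $V_1,V_2$ be i.i.d.\ positive $1/2$-stable variables, let $R>0$ be independent of them, and put $Y=R(V_1+V_2)$ and $X=V_1/(V_1+V_2)$. Conditioning on the copies of $R$ shows that every $T_n$ has the arcsine law. If $\PP\{R=16^j\}=2^{-j}$, $j\ge1$, then $y^{1/4}\PP\{Y>y\}$ is asymptotically periodic in $\log y$. The periodic function is not constant, because $\E V_1^{1/4+i\tau}\ne0$ for real $\tau$.

\medskip\noindent\textbf{Remark 2} Consider a random walk whose steps $Z$ are nonzero vectors in $[0,\infty)^d$. Take for $Y$ the sum of the coordinates of $Z$, and let $X=\langle\xi,Z\rangle/Y$, $\xi\in\R^d$. By the Cram\'er--Wold device, Theorem 1 decides, with no further assumption, whether the direction of the walk converges in distribution. For general real marks we do not know whether (\ref{C}) can be removed.\medskip

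Theorem 1 rests on two propositions. Write $\Phi(s)=1-\E e^{-sY}$. For $\Re z>0$ and a complex number $c=c(z)$, define
\[
I_z(s)=\int_0^s\E\big[(Y-cW_z)e^{-rW_z}\big]\dd r,\qquad s>0 .
\]

\noindent\textbf{Proposition 1} \textit{Fix $z$ and $c$. Then $Q_x(z)\to c$ as $x\to\infty$ if and only if
\begin{equation}\label{I}
I_z(s)=o(\Phi(s)),\quad\text{as }s\searrow0 .
\end{equation}
Moreover, (\ref{I}) implies that $\E(z+iT_n)^{-1}\to c$.}

\medskip\noindent\textbf{Proposition 2} \textit{If $T_n\to_dT$, then (\ref{I}) holds for all $\Re z>0$ with $c(z)=\E(z+iT)^{-1}$.}\medskip

Since $\{T_n\}$ is tight, and the values $\E(z+iT)^{-1}$, $z>0$, determine the law of $T$, Theorem 1 follows at once.

\section{Proofs}

The letter $C$ denotes constants that may change from line to line. For $\Re\lambda>0$ and $\xi\in\R$ let
\[
\Psi(\lambda,\xi)=1-\E e^{-\lambda Y-i\xi XY},\qquad\psi_z(s)=\Psi(zs,s)=1-\E e^{-sW_z}.
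\]
By (\ref{C}), with $u=\Re\lambda$,
\begin{equation}\label{b1}
|\partial_\lambda\Psi|\le\Phi'(u),\qquad|\partial_\xi\Psi|\le M\Phi'(u),\qquad\Re\Psi\ge\Phi(u),
\end{equation}
and $|1-\Psi|\le1-\Phi(u)$. The function $\Phi$ is concave and increases from $0$ to $1$, so
\begin{equation}\label{b2}
s\Phi'(s)\le\Phi(s),\qquad\min(1,r)\le\Phi(rs)/\Phi(s)\le\max(1,r).
\end{equation}
Hence, with $u=\Re z$ and $C$ depending on $z$, $c$ and $M$,
\begin{equation}\label{b3}
\begin{gathered}
|\psi_z'(s)|+|I_z'(s)|\le C\Phi'(us),\qquad|\psi_z(s)|+|I_z(s)|\le C\Phi(s),\\
|\psi_z(s)-\Phi(us)|\le Cs\Phi'(us).
\end{gathered}
\end{equation}
As in \cite{Br,MZ,KM}, we write the reciprocal of a sum as a Laplace integral:
\[
\E\frac1{z+iT_n}=n\int_0^\infty\E\big[Ye^{-sW_z}\big](1-\psi_z(s))^{n-1}\dd s .
\]
Since $n\int_0^\infty\psi_z'(1-\psi_z)^{n-1}\dd s=1$, this gives
\begin{equation}\label{id}
\E\frac1{z+iT_n}-c=\int_0^\infty n(1-\psi_z)^{n-1}\dd I_z .
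\end{equation}

\noindent\textit{Proof of Proposition 1} For $\Re w>0$ we have
\[
\tfrac14\min(1,\Re w/x)\le\Re\frac w{x+w}\le\Big|\frac w{x+w}\Big|\le\min(1,|w|/x).
\]
By (\ref{C}) and Jensen's inequality, the denominator of $Q_x(z)$ is therefore of exact order $\E\min(1,Y/x)$, that is, of exact order $\Phi(1/x)$. Also
\[
\E\frac{Y-cW_z}{x+W_z}=\int_0^\infty e^{-xs}\dd I_z(s)=\int_0^\infty e^{-r}I_z(r/x)\dd r .
\]
So $Q_x(z)\to c$ if and only if the last integral is $o(\Phi(1/x))$. This follows from (\ref{I}) by dominated convergence.

Conversely, the functions $r\mapsto I_z(rs)/\Phi(s)$ are bounded by $C\max(1,r)$ and are equicontinuous on compact subsets of $(0,\infty)$. If $Q_x(z)\to c$, then taking $x=\theta/s$, $\theta>0$, shows that each of their limit points as $s\searrow0$ has Laplace transform zero. Each limit point thus vanishes, which gives (\ref{I}).

Finally, assume (\ref{I}). Integrate by parts in (\ref{id}) and substitute $v=\Phi(us)$. For $n\ge2$ the modulus of the result is at most
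\[
Cn^2\int_0^1\varepsilon(v)\,v(1-v)^{n-2}\dd v,
\]
where $\varepsilon$ is bounded and $\varepsilon(0+)=0$. This tends to zero.\done

For Proposition 2 we assume that $T_n\to_dT$ and take $c(z)=\E(z+iT)^{-1}$. Averaging (\ref{id}) over a Poisson number of terms with mean $t$ yields
\begin{equation}\label{poi}
t\int_0^\infty e^{-t\psi_z}\dd I_z\to0,\quad\text{as }t\to\infty .
\end{equation}
Karamata's theorem does not apply directly, because $\psi_z$ traces a complex curve that may cross itself. The following lemma overcomes this.

\medskip\noindent\textbf{Lemma 1} \textit{For every $\Re z>0$ and $r>0$ we have $I_z(rs)-I_z(s)=o(\Phi(s))$ as $s\searrow0$.}\smallskip

\noindent\textit{Proof} Replacing $X$ by $X-\E T$ and $z$ by $z+i\E T$ changes neither $W_z$ nor $I_z$, and at most doubles $M$. So we may assume $\E T=0$. By dominated convergence,
\begin{equation}\label{b}
b(z):=\frac1{c(z)}-z=\frac1{zc(z)}\,\E\frac{izT}{z+iT}\to0,\quad\text{as }z\to\infty,\ |\arg z|\le\pi/4 .
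\end{equation}

\textit{Step 1: rescaling.} Let $s_k\searrow0$ and put
\[
q_k=\Phi(s_k),\qquad G_k(\lambda,\xi)=\Psi(\lambda s_k,\xi s_k)/q_k,\qquad f_k=G_k(\cdot,0).
\]
By (\ref{b1}) and (\ref{b2}), along a subsequence $G_k\to G$ locally uniformly. The limit is holomorphic in $\lambda$. With $f=G(\cdot,0)$ and $u=\Re\lambda$,
\begin{equation}\label{G}
|\partial_\lambda G|\le f'(u),\quad|G(\lambda,\xi)-G(\lambda,\xi')|\le M|\xi-\xi'|f'(u),\quad\Re G\ge f(u).
\end{equation}
Put $\gamma_z(s)=G(zs,s)$. On compact subintervals of $(0,\infty)$ the complex measures $\iota_{z,k}(\dd s)=q_k^{-1}\dd I_z(s_ks)$ have uniformly bounded densities and converge weakly to
\[
\iota_z(\dd s)=\partial_\lambda G(zs,s)\,\dd s-c(z)\,\dd\gamma_z(s).
\]
It suffices to prove that $\iota_z=0$ for all $z$.

This is clear if $f$ is constant. Otherwise $f'$ is positive and completely monotone, hence log-convex, so $-f''/f'$ is bounded on $[1/4,\infty)$. In particular $f'$ varies by a bounded factor on $[\lambda_0-1/4,\lambda_0+2]$, uniformly in $\lambda_0\ge1/2$.

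\smallskip\textit{Step 2: a local uniqueness statement.} Let $\lambda_0=\lambda_0(z)\ge1/2$ be given for large real $z$, and put $\lambda_1=\lambda_0+1$. Suppose that $\iota_z$ vanishes on the possibly empty interval $(1/(2z),\lambda_0/z)$. Suppose also that, as $z\to\infty$,
\begin{equation}\label{star}
G(\lambda,\xi)-f(\lambda)=o(f'(\lambda_0))
\end{equation}
uniformly for $0\le\xi\le\lambda_1/z$ and complex $\lambda$ within distance $1/4$ of $[\lambda_0,\lambda_1]$. We claim that for all large $z$
\begin{equation}\label{claim}
\iota_z\text{ vanishes on }\{s:\max(\lambda_0,3/4)\le zs\le\lambda_0+3/4\}.
\end{equation}

By Cauchy's estimate, (\ref{star}) gives $\partial_\lambda G=(1+o(1))f'$ for $\lambda\in[\lambda_0,\lambda_1]$ and $0\le\xi\le\lambda_1/z$. Together with (\ref{G}), this shows that for large $z$ the function $\Re\gamma_z$ is strictly increasing on $J=[\lambda_0/z,\lambda_1/z]$. Thus $\Gamma=\gamma_z(J)$ is the graph of a continuous function and has area zero. By (\ref{G}) and (\ref{star}), for large $z$ the set in (\ref{claim}) is mapped by $\gamma_z$ into the strip
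\[
D=\{w:(1+M/z)f(1/2)<\Re w<f(\lambda_1)\}.
\]

Fix such a $z$, and let $m_k$ be the image of $\iota_{z,k}$ under $s\mapsto G_k(zs,s)$. For all $s>0$,
\begin{equation}\label{sec}
\Re G_k(zs,s)\ge f_k(zs),\qquad|G_k(zs,s)-f_k(zs)|\le(M/z)f_k(zs).
\end{equation}
So $m_k$ is carried by the sector $\Sigma=\{|\Im w|\le(M/z)\Re w\}$, and by (\ref{b3}) we have $|m_k|\{\Re w\le R\}\le CR$ for all $R>0$. Let $m$ be a vague limit point of $\{m_k\}$. Using (\ref{poi}) at time $t/q_k$ we get
\[
\int e^{-tw}m(\dd w)=0,\qquad t>0 .
\]
By (\ref{sec}), the ranges $zs\le1/2$ and $zs\ge\lambda_1$ contribute nothing to $m$ inside $D$. Hence, inside $D$, the measure $m$ is the image of $\iota_z|_J$ under $\gamma_z$, and it is carried by $\Gamma$.

Consider the Cauchy transform
\[
\widehat m(\zeta)=\int\frac{e^{-w}}{w-\zeta}\,m(\dd w),
\]
which is holomorphic off the support of $m$. For $\Re\zeta<0$ it equals $\int_0^\infty e^{t\zeta}\int e^{-(1+t)w}m(\dd w)\,\dd t=0$, so it vanishes outside $\Sigma$. From each point of $D\setminus\Gamma$ there is a vertical half-line that misses $\Gamma$ and leaves $\Sigma$. Therefore $\widehat m=0$ almost everywhere in $D$. Since $\bar\partial\widehat m=-\pi e^{-w}m$ in the sense of distributions, $m$ vanishes in $D$. As $\gamma_z$ is injective on $J$, (\ref{claim}) follows.

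\smallskip\textit{Step 3: continuation.} Call an open interval \textit{null} if $\iota_z$ vanishes on it for all $\Re z>0$. The $\iota_z$-measure of a compact interval is holomorphic in $z$, so it is enough to check this for $z$ in some real interval.

First take $\lambda_0=1/2$. Then (\ref{star}) follows from (\ref{G}), so $\iota_z$ vanishes on $[3/(4z),5/(4z)]$ for all large $z$. Thus every sufficiently small $s>0$ has a null neighborhood, and there is a largest $\xi_0\in(0,\infty]$ for which $(0,\xi_0)$ is null.

Suppose that $\xi_0<\infty$. For $s<\xi_0$ and all $z$ we have $\gamma_z'(s)=\partial_\lambda G(zs,s)/c(z)$. Since $\partial_\lambda G$ is jointly continuous, this says that
\[
\partial_\xi G(\lambda,\xi)=b(\lambda/\xi)\,\partial_\lambda G(\lambda,\xi),\qquad0<\xi<\xi_0 .
\]
Now take $\lambda_0=z\xi_0$. Integrate the last equation over $(0,\min(\xi,\xi_0))$, and use (\ref{G}) on the remaining range, whose length is at most $1/z$. In view of (\ref{b}) this gives (\ref{star}). So $\iota_z$ vanishes on $(0,\xi_0+3/(4z))$ for all large $z$. Letting $z$ run through a fixed interval, we contradict the maximality of $\xi_0$.\done

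\noindent\textit{Proof of Proposition 2} Fix $z$, write $I=I_z$ and $u=\Re z$, and let
\[
\widetilde I(s)=\frac1{\log2}\int_1^2I(rs)\frac{\dd r}r,\qquad\varphi_t(s)=t\big(e^{-t\psi_z(s)}-e^{-t\Phi(us)}\big).
\]
By Lemma 1, $|I(s)-\widetilde I(s)|+s|\widetilde I'(s)|\le\varepsilon(s)\Phi(us)$, with $\varepsilon$ bounded and $\varepsilon(0+)=0$. By (\ref{b1}) and (\ref{b3}),
\[
|\varphi_t(s)|/s+|\varphi_t'(s)|\le Ct^2e^{-t\Phi(us)}\Phi'(us).
\]
Consequently, as $t\to\infty$,
\[
\begin{split}
\Big|\int\varphi_t\,\dd I\Big|&=\Big|\int\varphi_t\,\dd\widetilde I-\int(I-\widetilde I)\varphi_t'\,\dd s\Big|\\
&\le C\int_0^\infty\varepsilon(s)\,t^2\Phi(us)e^{-t\Phi(us)}\Phi'(us)\,\dd s\to0 .
\end{split}
\]
So (\ref{poi}) remains true with $\psi_z(s)$ replaced by $v=\Phi(us)$. In this variable $\dd I=\rho(v)\dd v$ with $\rho$ bounded, and $t\int_0^1e^{-tv}\rho(v)\dd v\to0$. Karamata's Tauberian theorem \cite[\S1.7]{BGT}, applied to the nonnegative functions $C+\Re\rho$ and $C+\Im\rho$, gives $\int_0^v\rho=o(v)$. This is (\ref{I}).\done

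\noindent\textit{Proof of Theorem 2} We average over scales, using a smooth form of the P\'olya peak method of Drasin and Shea (see \cite[\S2.5]{BGT}). For $0\le\alpha\le1$ and $s\le1$ we have $\Phi(s)\le s^\alpha\E Y^\alpha$, $\PP\{Y>1/s\}\le C\Phi(s)$ and $\Phi(s)\ge s\Phi(1)$. Hence
\[
\liminf_{s\searrow0}\log\Phi(s)/\log s=\beta .
\]
For $\varepsilon,a\in(0,1)$ let
\[
\omega(s)=s^{-\beta}e^{-\varepsilon|\log(s/a)|},\qquad\Lambda=\int_0^\infty\Phi(s)\omega(s)\frac{\dd s}s<\infty .
\]
Let $a\searrow0$ along a sequence realizing the lower limit. Then $\Lambda\ge C^{-1}\Phi(a)a^{-\beta}=a^{o(1)}$, whereas the integral over any fixed half-line $s\ge\delta>0$ is $O(a^\varepsilon)$. We can therefore choose $\varepsilon_j\to0$ and $a_j$ so that the probability measures $\Lambda_j^{-1}\Phi(s)\omega_j(s)\dd s/s$ converge to the unit mass at $0$. Put
\[
B_j(\lambda,\xi)=\frac1{\Lambda_j}\int_0^\infty\Psi(\lambda s,\xi s)\omega_j(s)\frac{\dd s}s .
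\]
This is a mixture of compound Poisson exponents, so $e^{-B_j}=\E e^{-\lambda V_j-i\xi U_j}$ for a pair with $V_j\ge0$. Also $B_j(1,0)=1$, and $B_j$ inherits the bounds (\ref{b1}) and (\ref{b2}), with $B_j(\cdot,0)$ in place of $\Phi$. Along a subsequence, $B_j\to B$ locally uniformly.

The ratio $\omega_j(s/r)/\omega_j(s)$ tends to $r^\beta$ uniformly in $s$. Thus
\[
B(r\lambda,r\xi)=r^\beta B(\lambda,\xi),\qquad B(\lambda,0)=\lambda^\beta .
\]
The second identity shows that $\{V_j\}$ is tight, and the continuity of $B(1,\cdot)$ then shows that $\{U_j\}$ is tight. So $e^{-B}=\E e^{-\lambda V-i\xi U}$ for a strictly $\beta$-stable pair $(V,U)$ with $V>0$.

We have $|s\omega_j'+\beta\omega_j|\le\varepsilon_j\omega_j$ almost everywhere. By Proposition 2,
\[
\Lambda_j^{-1}\int\omega_j\,\dd I_z=-\Lambda_j^{-1}\int I_z\omega_j'\,\dd s\to0 .
\]
Integrating by parts only in the term $c(z)\psi_z'$ of $I_z'$, we see that the left side also equals $\partial_\lambda B_j(z,1)-\beta c(z)B_j(z,1)+O(\varepsilon_j)$. Hence $\partial_\lambda B(z,1)=\beta c(z)B(z,1)$. By homogeneity,
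\[
\E\frac1{z+iU/V}=\int_0^\infty\partial_\lambda B(zs,s)e^{-B(zs,s)}\dd s=\frac{\partial_\lambda B(z,1)}{\beta B(z,1)}=c(z),
\]
so $T=_dU/V$.

If $\beta=1$, then $V=1$ and $T$ is strictly $1$-stable and integrable, hence constant. Let $\beta<1$. If the L\'evy measure of $(V,U)$ charged the axis $\{0\}\times\R$, then $U$ would contain an independent $\beta$-stable summand and $\E|T|$ would be infinite. So, by homogeneity, this measure is the image under $(y,x)\mapsto(y,xy)$ of a multiple of $y^{-1-\beta}\dd y\,\PP\{X^*\in\dd x\}$, for some $X^*$. Thus $B(\lambda,\xi)=\E(\lambda+i\xi X^*)^\beta$, which gives (\ref{BL}). Given the jumps that make up $V$, the ratio $U/V$ is a weighted sum of independent copies of $X^*$. Therefore $\E|T|<\infty$ forces $\E|X^*|<\infty$.\done

\noindent\textit{Proof of Theorem 3} The idea is that Breiman laws have some polynomial smoothness, while logarithmic smoothness is enough when $\log Y$ has a Cauchy law.

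\smallskip\textit{Step 1: the law $\mu$.} Let $\chi\ge0$ be smooth, nonzero and supported in $[-1/2,1/2]$. Put
\[
\delta(x)=\varepsilon\chi(x)\Big(\sum_{j\ge1}j^{-5}\cos(2^jx)-\kappa\Big),
\]
with $\kappa$ chosen so that $\int\delta=0$, and $\varepsilon>0$ so that $|\delta|\le1/(2\pi)$. Let $\mu$ have density $p(x)=\pi^{-1}(1-x^2)^{-1/2}+\delta(x)$ on $(-1,1)$. Split
\[
L(\zeta)=\int\Log(\zeta-x)\,\mu(\dd x)=L_0(\zeta)+L_1(\zeta)
\]
accordingly, so that $L_0'(\zeta)=(\zeta^2-1)^{-1/2}$.

The modulus of continuity of $\delta$ is $O(\log^{-4}(2/t))$. With $x=\Re\zeta$ we have $L_1''(\zeta)=-\int_\R(\delta(y)-\delta(x))(\zeta-y)^{-2}\dd y$. Splitting this integral at $|y-x|=\sqrt t$ gives
\begin{equation}\label{L1}
|L_1''(\zeta)|\le\frac C{t\log^4(2/t)},\qquad\Im\zeta\ge t,\ 0<t\le1 .
\end{equation}
In particular $L_1'$ is bounded and continuous up to the real axis, and
\begin{equation}\label{dens}
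-\Im L'(x+i0)=\pi p(x)\ge\tfrac12(1-x^2)^{-1/2},\qquad|x|<1 .
\end{equation}

Suppose that $\mu$ were a Breiman law of index $\beta$. Integrating (\ref{BL}) with $\zeta=iz$ gives $e^{\beta L(\zeta)}=\E(\zeta-X^*)^\beta$, and so
\[
\int_\R\big|(e^{\beta L})''(x+it)\big|\dd x\le Ct^{\beta-1}.
\]
For $|x|\le3/4$ and $0<t\le1$ the functions $L$, $L'$ and $L_0''$ are bounded at $x+it$. For $|x|>3/4$ we have $|L_1''(x+it)|\le Cx^{-2}$. It follows that $\int_\R|L_1''(x+it)|\dd x\le Ct^{\beta-1}$. Taking Fourier transforms, we get $ke^{-kt}|\widehat\delta(k)|\le Ct^{\beta-1}$ for $k>0$. The choice $t=1/k$ yields $\widehat\delta(k)=O(k^{-\beta})$. This is impossible, because $\widehat\delta(2^j)$ is of exact order $j^{-5}$.

\smallskip\textit{Step 2: a positive kernel.} Let $g(v)=A/(\pi(A^2+v^2))$, where $A\ge10$ is chosen below. A direct computation shows that for real $v$ and $|\Im\eta|\le\pi$
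\begin{equation}\label{g}
|g(v+\eta)-g(v)|+|g'(v+\eta)|\le CA^{-1}(1+|\eta|^2)g(v),
\end{equation}
with $C$ independent of $A$. The functions $L'$ and $\ell(\zeta)=\int\Log(1-x/\zeta)\mu(\dd x)$ are holomorphic off $[-1,1]$, and $|\Im\ell|\le\pi$. For $w\notin[-1,1]$ define
\[
K(w,v)=\int_0^\infty\big[g'(v+\eta)L'(\zeta)^2-g(v+\eta)L''(\zeta)\big]w\,\dd r,
\]
where $\zeta=(1+r)w$ and $\eta=\log\frac r{1+r}-\ell(\zeta)$. This kernel is suggested by the inversion of the generalized Stieltjes transform \cite{Su}, applied to the Markov--Krein identity (see \cite{Pi}) with an imaginary exponent.

The function $K(\cdot,v)$ is holomorphic, is real for real $w$, and satisfies
\[
\lim_{w\to\infty}wK(w,v)=\int_0^1(g+g')(v+\log y)\,\dd y=g(v).
\]
For $\Im w>0$ use the variable $y=rw$, so that $\zeta=w+y$ and $\eta=\Log y-L(w+y)$. By Cauchy's theorem the ray of integration can be turned to $y=it$, $t>0$. Let $|w|\le2$, $\Delta=|w^2-1|$ and $v^*=v+\log\Delta$. On the vertical ray,
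\[
|\eta-\log\Delta|\le C+|\log(t/\Delta)|+\log(1+t).
\]
By (\ref{L1}), at the point $\zeta=w+it$,
\[
|L''|+|L'|^2\le
\begin{cases}
C(\Delta+t)^{-3/2}+Ct^{-1}\log^{-4}(2/t),&t\le1,\\
Ct^{-2},&t>1 .
\end{cases}
\]
Hence $\int_0^\infty(1+|\eta-\log\Delta|^2)(|L''|+|L'|^2)\dd t\le C\Delta^{-1/2}$. Since $-\int L''(w+y)\dd y=L'(w)$, the bound (\ref{g}) gives
\[
|K(w,v)-g(v^*)L'(w)|\le CA^{-1}g(v^*)\Delta^{-1/2}.
\]
By (\ref{dens}) we can fix $A$ so large that, for every $v$, the harmonic function $-\Im K(\cdot,v)$ on the upper half-plane has nonnegative lower limits on $(-1,1)$. It tends to zero at real points outside $[-1,1]$ and at infinity, and it is $O(|w\mp1|^{-1/2})$ near $\pm1$. By the Phragm\'en--Lindel\"of principle it is nonnegative. So
\[
K(w,v)=\int\frac{\sigma_v(\dd x)}{w-x}
\]
for a positive measure $\sigma_v$ on $[-1,1]$ of mass $g(v)$. Let $(X,\log Y)$ have the law $\sigma_v(\dd x)\dd v$.

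\smallskip\textit{Step 3: the law of $T_n$.} Fix a nonzero purely imaginary $h$. For large $w>0$ put
\[
\mathcal RH(w)=-h^{-1}\int_0^\infty y^{-h}H''(w+y)\,\dd y .
\]
The beta integral shows that $\mathcal R$ maps $(\zeta-x)^h$ to $1/(w-x)$, and maps $\zeta^{h-j}$, $j=0,1,\ldots$, to a nonzero multiple of $w^{-j-1}$. So $\mathcal R$ is injective on functions of the form $\zeta^h$ times a convergent power series in $1/\zeta$. Shifting the contour gives $\int e^{hv}g(v+\eta)\dd v=e^{-h\eta}\E Y^h$, and therefore
\[
\E\frac{Y^h}{w-X}=\int e^{hv}K(w,v)\,\dd v=\E Y^h\cdot\mathcal R(e^{hL})(w).
\]
By injectivity, $\E[Y^h(\zeta-X)^h]=e^{hL(\zeta)}\E Y^h$. That is,
\begin{equation}\label{type}
Y(\zeta-X)=_de^{L(\zeta)}Y,\qquad\zeta>1 .
\end{equation}
This identity passes to sums of independent copies. With $S_n=Y_1+\dots+Y_n$, Frullani's integral gives
\[
\E\log(\zeta-T_n)=\int_0^\infty\Big(\E e^{-sS_n}-\E e^{-se^{L(\zeta)}S_n}\Big)\frac{\dd s}s=L(\zeta).
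\]
Hence $T_n$ has the same moments as $\mu$, and so has law $\mu$.

\smallskip\textit{Step 4: the tail.} The identity (\ref{type}) survives when $Y$ is multiplied by an independent $R>0$. Take $\PP\{R=r_j\}=2^{-j}$, $j\ge1$, with $r_j$ increasing so fast that $\PP\{r_{j-1}Y>r_j\}\le2^{-j}$. Then
\[
\PP\{RY>r_j\}\le3\cdot2^{-j},\qquad\PP\{r_j<RY\le2r_j\}\ge2^{-j}\PP\{1<Y\le2\}.
\]
So the tail of $RY$ is not slowly varying. It is not regularly varying with a negative index either, since $RY$ has no moment of positive order. The pair $(X,RY)$ has all the required properties.\done

For Theorem 4 we use standard facts on spherical harmonics, which can be found in \cite{DX}. Give $S^{d-1}$ its uniform probability measure. Let $\mathcal H_k$ be the space of spherical harmonics of degree $k$, and $\Pi_k$ the orthogonal projection onto it. For $H\in\mathcal H_k$,
\begin{equation}\label{sup}
\|H\|_\infty\le C(1+k)^{(d-2)/2}\|H\|_2 .
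\end{equation}
Let $\Theta$ be uniform on the sphere and let $\chi_m$ be a chi variable with $m$ degrees of freedom. For even $k\ge4$ let $D_k$ be $\mathrm{Beta}(1,k/2-1)$, and let $D_2=1$. All these variables are taken independent.

\medskip\noindent\textbf{Lemma 2} \textit{Let $k\ge2$ be even and $H\in\mathcal H_k$. For $x=r\theta$ with $|\theta|=1$,
\[
r^2e^{-r^2/2}H(\theta)=(-1)^{k/2}c_k\,\E\big[H(\Theta)e^{iR_k\langle x,\Theta\rangle}\big],
\]
where $R_k=\chi_{d+k}/\sqrt{D_k}$ and $c_k=2\Gamma(\frac{d+k}2)/(\Gamma(\frac d2)\Gamma(\frac k2))$. In particular $c_k\le Ck^{d/2}$ and $\E\log^2R_k\le C\log^2k$.}\smallskip

\noindent\textit{Proof} In polar coordinates, Hecke's identity for a Gaussian vector with covariance $a$ times the identity reads
\[
r^ke^{-ar^2/2}H(\theta)=(-1)^{k/2}a^{-k/2}\,\E\chi_d^k\;\E\big[H(\Theta)e^{i\sqrt a\,\chi_{d+k}\langle x,\Theta\rangle}\big].
\]
For $k=2$ take $a=1$. For $k\ge4$ integrate over $a$, using
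\[
r^{2-k}e^{-r^2/2}=\frac{2^{1-k/2}}{\Gamma(k/2-1)}\int_1^\infty(a-1)^{k/2-2}e^{-ar^2/2}\dd a,
\]
and take $1/a$ as the new variable. The two bounds follow from the explicit formulas.\done

\noindent\textit{Proof of Theorem 4} \textit{Step 1: a Banach algebra.} Let $\mathcal B$ be the completion of the real even polynomials on $S^{d-1}$ under
\[
\|\phi\|=\sum_k(1+k)^{d-1}\log^2(2+k)\,\|\Pi_k\phi\|_2,
\]
to which we add $\|\phi\|_{C^2}$ when $d\ge3$. By (\ref{sup}), $\mathcal B$ consists of continuous functions.

Let $H\in\mathcal H_k$ and $H'\in\mathcal H_l$, with $l\le k$. Their product has components only in the degrees $k-l,\ldots,k+l$. By the Cauchy--Schwarz inequality and (\ref{sup}),
\[
\sum_j\|\Pi_j(HH')\|_2\le(2l+1)^{1/2}\|HH'\|_2\le C(1+l)^{(d-1)/2}\|H\|_2\|H'\|_2 .
\]
The weights of these degrees are at most $C$ times the weight of $k$. Thus $\|\phi\phi'\|\le C\|\phi\|\|\phi'\|$ for all $\phi,\phi'\in\mathcal B$.

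For $\phi\in\mathcal B$ put $N_\phi(r\theta)=re^{\phi(\theta)}$. If $d\ge3$ and $\|\phi\|$ is small, then $\phi$ is small in $C^2$, so $N_\phi$ is a norm close to the Euclidean one.

\smallskip\textit{Step 2: every small $\phi$ gives a standard.} Now let $g(v)=1/(\pi(1+v^2))$. Since $\pi g(v)=\Im(v-i)^{-1}$, we have $|g^{(m)}|\le m!\,g$. Also $g(v-a)\le2(1+a^2)g(v)$ for real $a$. Define
\[
F_m(r)=\int_\R\exp(-r^2e^{2v}/2)\,g^{(m)}(v)\,\dd v .
\]
Then $F_0$ is the characteristic function of a nondegenerate scale mixture $Z_0$ of normal laws. For small $\|\phi\|$, the Taylor series of $g$ gives
\begin{equation}\label{ser}
F_0(N_\phi(r\theta))=F_0(r)+\sum_{m\ge1}\frac{(-1)^m}{m!}\sum_kF_m(r)\,\Pi_k(\phi^m)(\theta).
\end{equation}
Each term is the Fourier transform of a signed measure on $\R^d$. We compute its density at the point $e^w\vartheta$ with respect to $\dd w\,\dd\vartheta$, where $w\in\R$ and $\vartheta\in S^{d-1}$.

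The function $F_m(r)$ corresponds to the density $\E g^{(m)}(w-\log\chi_d)$. For $m=0$ this is at least $c_0g(w)$ with $c_0>0$. For every $m$ its modulus is at most $Cm!\,g(w)$.

For $m\ge1$, integration by parts gives
\[
F_m(r)=\int_\R r^2e^{2v}\exp(-r^2e^{2v}/2)\,g^{(m-1)}(v)\,\dd v .
\]
By Lemma 2, if $H\in\mathcal H_k$ with $k\ge2$ even, then $F_m(r)H(\theta)$ corresponds to the density
\[
(-1)^{k/2}c_kH(\vartheta)\,\E g^{(m-1)}(w-\log R_k).
\]
By Lemma 2 and (\ref{sup}), its modulus is at most $Cm!\,k^{d-1}\log^2k\,\|H\|_2\,g(w)$.

Summing, we find that (\ref{ser}) is the Fourier transform of an integrable density which is at least
\[
\Big(c_0-C\sum_{m\ge1}\|\phi^m\|\Big)g(w).
\]
By Step 1 this is positive for all $\phi$ in a small open ball $\mathcal U$ about $0$ in $\mathcal B$. For such $\phi$, the function $F_0(N_\phi(x))$ is the characteristic function of a random vector $Z$, and (\ref{ver}) holds with $N=N_\phi$.

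\smallskip\textit{Step 3: a generic $\phi$ embeds in no $L_p$.} Fix $0<p\le1$, and write $\mathcal T_p\sigma$ for the right side of (\ref{Lp}) restricted to the sphere. We may take $\sigma$ to be even. By the Funk--Hecke formula, $\mathcal T_p$ acts on $\mathcal H_k$, $k$ even, as multiplication by
\[
\tau_k=(-1)^{k/2}\,\frac{\Gamma(\frac d2)\Gamma(\frac{p+1}2)}{\sqrt\pi\,\Gamma(-\frac p2)}\,\frac{\Gamma(\frac{k-p}2)}{\Gamma(\frac{k+d+p}2)}\ne0 .
\]
For $k\ge2$ these numbers alternate in sign, and $|\tau_k|$ is of exact order $k^{-d/2-p}$. For an even polynomial $P$, the only even measure with $\mathcal T_p\sigma=P$ has the continuous density $\mathcal T_p^{-1}P=\sum\tau_k^{-1}\Pi_kP$.

Let $\mathcal E_p$ be the set of $\phi\in\mathcal U$ for which $N_\phi$ satisfies (\ref{Lp}). By weak compactness it is closed in $\mathcal U$. Suppose that it has an interior point. The logarithmic series shows that $\phi\mapsto e^{p\phi}$ is an open map of $\mathcal B$. So there are an even polynomial $P$ and an $\varepsilon>0$ such that
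\[
\mathcal T_p^{-1}\big(P\pm\varepsilon P'/\|P'\|\big)\ge0
\]
for all nonzero even polynomials $P'$. Evaluating at $e_1=(1,0,\ldots,0)$, we get
\begin{equation}\label{bd}
|\mathcal T_p^{-1}P'(e_1)|\le C\|P'\| .
\end{equation}

For large even $k$ let $H_k\in\mathcal H_k$ be the zonal harmonic with $H_k(e_1)=1$. Then $\|H_k\|_\infty=1$ and $\|H_k\|_2\le Ck^{-(d-2)/2}$. The three-term recurrence gives
\[
P_k:=(1-\theta_1^2)H_k=-a_kH_{k+2}+(a_k+b_k)H_k-b_kH_{k-2},
\]
with $a_k,b_k\to1/4$. The three terms of $\mathcal T_p^{-1}P_k(e_1)$ have the same sign, so
\[
|\mathcal T_p^{-1}P_k(e_1)|\ge C^{-1}k^{d/2+p}.
\]
On the other hand $\|P_k\|\le Ck^{d/2}\log^2k$. For the $C^2$ part of the norm, this follows from Bernstein's inequality $\|P_k\|_{C^2}\le Ck^2\|P_k\|_\infty$. Indeed $\|P_k\|_\infty\le1$, which suffices for $d\ge4$, while for $d=3$ the Legendre bound $(1-\theta_1^2)^{1/4}|H_k|\le Ck^{-1/2}$ of \cite[Theorem 7.3.3]{Sz} applies. For large $k$ these estimates contradict (\ref{bd}).

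Thus $\mathcal E_p$ is nowhere dense. By Baire's theorem there are $\phi\in\mathcal U$, arbitrarily close to $0$, that belong to none of the sets $\mathcal E_{1/j}$, $j\ge1$. Since $L_p$ embeds isometrically in $L_q$ for $0<q<p\le2$, such an $N_\phi$ satisfies (\ref{Lp}) for no $p\in(0,2]$.\done

\end{document}
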